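\documentclass[10pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=31mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\A}{\mathcal{A}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\Id}{\mathbf{I}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\newtheorem{thm}{Theorem}
\newtheorem{lmm}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prp}{Proposition}
\newtheorem{alg}{Algorithm}
\newtheorem{rmk}{Remark}

\title{Convergence of spectral normalization for noisy quantum circuits:\\
polynomial-time sampling beyond a constant depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study classical simulation of quantum circuits on a $d$-dimensional lattice in which each of the $n$ qubits is depolarized with probability $p$ after every layer. No randomness or algebraic structure is assumed of the gates. We prove that there is a threshold of order $p^{-1}\log(1/p)$, independent of $n$, such that at every larger depth the output distribution can be sampled, and each of its probabilities computed, with multiplicative error $\epsilon$ in time polynomial in $n/\epsilon$. This confirms a conjecture of Nelson, Rajakumar and Gullans, whose algorithm needs logarithmic depth and quasi-polynomial time. The circuit is embedded in a family with many parameters, and conditional probabilities are obtained by carrying out a normalization in a sparse polynomial space. Hypercontractivity shows that the normalized quantity is analytic in a polydisc of fixed radius, which gives an algebraic rate of convergence. The result is stable under small non-unital errors in the gates. It also yields a polynomial-time algorithm for Pauli expectation values at every depth, and an approximate Markov property of the output distribution beyond the threshold.
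\end{abstract}

\section{Introduction}

Many present-day quantum experiments run without error correction, and the question of when a classical computer can reproduce their output has grown into a subject of its own. Depolarizing noise drives the output of any unitary circuit on $n$ qubits to the uniform distribution once the depth is a large enough multiple of $\log n$ \cite{abin96}. At the other extreme, some weakly noisy lattice circuits of small constant depth cannot be sampled to multiplicative accuracy unless the polynomial hierarchy collapses \cite{fujiitamate16}. The depths in between are much less well understood.

Several algorithms cover parts of this range. Strong noise can be handled by percolation, as shown by Aharonov in \cite{aharonov00}. For weak noise, Aharonov et al.\ gave a polynomial-time sampler for random circuits that anticoncentrate \cite{agllv23}, and Schuster et al.\ computed expectation values for arbitrary circuits on average over the input state \cite{schuster24}. A depth threshold independent of $n$ was found by Rajakumar, Watson and Liu for IQP circuits \cite{rwl25} and by Nelson et al.\ for Clifford circuits \cite{nrhg24}. Both proofs rely on the special form of the gates. The strongest result for arbitrary geometrically local circuits that we are aware of is due to Nelson, Rajakumar and Gullans \cite{nrg25}. They sample in quasi-polynomial time beyond a critical depth of order $\log n$, and they conjecture that a critical depth independent of $n$ suffices for efficient sampling. Samplers have also been derived under the hypothesis that the output distribution is approximately Markov \cite{lee25,zhang25}.

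We prove the conjecture with a method whose normalization step has a parallel in the numerical analysis of stochastic eigenvalue problems. In the spectral inverse iteration analyzed by Hakula and Laaksonen \cite{hakulalaaksonen17}, a normalized vector that depends on many parameters is sought in a sparse polynomial space. The normalization is itself performed in that space, by solving a projected equation of the form $P_{\A}(su)=v$, and analyticity of the normalized vector accounts for an error that is algebraic in $\#\A$. Our treatment of conditional probabilities is similar. A marginal probability of the circuit depends on all the measured qubits at once, and we make no attempt to approximate it by a short expansion. The quotient of two successive marginals does have a short expansion, and it can be found from a small number of coefficients of the numerator and the denominator.

Our setting is a circuit of depth $D$ on a subset of $\mathbb{Z}^d$, with nearest-neighbour gates, a product input state and noise rate $p$. The gates may be arbitrary unitaries. More generally, they may be any channels within distance $\eta$ of unital ones. We write $\Pr(\pi_z\,|\,\pi)$ for the probability of an outcome $\pi_z$ at the site $z$, given a record $\pi$ of outcomes at any other sites.

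The main result holds whenever $D\ge D_*$ and $\eta\le\eta_*$, where $D_*=O(p^{-1}\log(1/p))$ and $\eta_*$ is a constant multiple of $D_*^{-(d+1)}$. We construct multi-index sets $\A_k$ and approximations $\Pr_k$ such that
\begin{equation}
\label{eq:main1}
|\Pr(\pi_z\,|\,\pi)-{\Pr}_k(\pi_z\,|\,\pi)|\le 2^{-k}\le(\#\A_k)^{-r},
\end{equation}
where $r>0$ depends only on $d$. The cost of computing $\Pr_k$ is independent of $n$ and $D$. Drawing the outcomes one at a time then produces a distribution $\widehat{\Pr}$ with
\begin{equation}
\label{eq:main2}
e^{-\epsilon}\le\widehat{\Pr}(\pi)/\Pr(\pi)\le e^{\epsilon}\quad\text{for all outcomes }\pi,\qquad\text{at cost }(2n/\epsilon)^{O(D_*^d)}.
\end{equation}

The estimate \eqref{eq:main1} is Theorem \ref{thm:conditional} and \eqref{eq:main2} is Theorem \ref{thm:sampling}. Both rest on Lemma \ref{lmm:window}, which shows that a bounded number of noisy layers gains a small factor for every block of qubits on which an operator is traceless. The gain holds between two norms that are close to the trace norm and the operator norm, so it is not lost to the purity of the input or to conditioning on the output. Proposition \ref{prp:analyticity} turns this into analyticity, and Proposition \ref{prp:sparse} into the algebraic rate.

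Several of the tools are known. The hypercontractive inequality is due to King \cite{king14}, who extended a result of Montanaro and Osborne \cite{montanaroosborne10}. Entropy and R\'enyi divergence estimates have been carried through the gates of noisy circuits in \cite{francagarcia21,depalma23}, and \cite{nrg25} combines entropy decay with geometric locality. Expansions over space-time blocks are standard for quantum lattice systems, see \cite{yarotsky06}, and our proof of analyticity follows Dobrushin's induction for polymer models \cite{dobrushin96,koteckypreiss86}. Since we project onto monomials, the algorithm is closely related to the methods of Barvinok \cite{barvinok16}, Patel and Regts \cite{patelregts17}, and Helmuth, Perkins and Regts \cite{hpr20}. Such methods have been applied to quantum problems in \cite{bgm21,wildalhambra23,yinlucas23}. The contribution of this paper is the estimate that makes them applicable to every circuit, at every positive noise rate and every depth beyond $D_*$.

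Two further consequences are given. Pauli expectation values can be computed to error $\epsilon$ in time polynomial in $1/\epsilon$ at all depths, including those below $D_*$. For $d\ge2$, direct simulation of a light cone of logarithmic depth gives only a quasi-polynomial bound. Moreover, beyond $D_*$ the output distribution has an approximate Markov property of the kind assumed in \cite{lee25,zhang25}.

Section \ref{sec:problem} sets up the model and its parametrization. Analyticity is proved in Section \ref{sec:analyticity}, and the sparse polynomial spaces are described in Section \ref{sec:sparse}. Section \ref{sec:algorithm} contains the algorithms, their error analysis and an example concerning the size of the threshold. The two consequences are derived in Section \ref{sec:consequences}.

\section{Problem statement}
\label{sec:problem}

We first describe the circuits and the quantities to be computed. We then attach one parameter to each block of qubits and each window of layers. Throughout, constants in $O(\cdot)$ depend only on $d$ unless stated otherwise.

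\subsection{Model problem}

Let $\Lambda\subset\mathbb{Z}^d$ be a set of $n$ sites, each carrying a qubit. Distances are measured in the maximum norm. A \emph{layer} consists of gates on pairwise disjoint sets, each of which is a single site or two sites at distance one, followed by the depolarizing channel
\[
\Nn(X)=(1-p)X+\tfrac{p}{2}\tr(X)\,\Id,\qquad 0<p\le\tfrac12,
\]
on every qubit. A \emph{gate} is a quantum channel $\Gamma$ for which there is a unital channel $\Gamma_0$ on the same qubits with
\begin{equation}
\label{eq:gates}
\|\Gamma-\Gamma_0\|_{\diamond}\le\eta .
\end{equation}
Unitary gates satisfy this with $\eta=0$. The channels $\Gamma_0$ are used only in the analysis. The circuit applies $D\ge1$ layers to a product state $\bigotimes_x\rho_x$, and we denote its output by $\rho$.

A \emph{record} on $S\subset\Lambda$ is a family $\pi=(\pi_x)_{x\in S}$ of rank-one projections on single qubits. Its probability is
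\[
\Pr(\pi)=\tr\Big(\rho\bigotimes_{x\in S}\pi_x\Big).
\]
Given $z\notin S$ and a rank-one projection $\pi_z$, we write $\pi'$ for the extended record and set $\Pr(\pi_z\,|\,\pi)=\Pr(\pi')/\Pr(\pi)$. The sampling problem is to draw a record on $\Lambda$ when every qubit is measured in a given basis, for instance the computational one.

We count arithmetic operations, and we assume random access to the gates, the input states and the record.

\subsection{Parametrization of the circuit}

Define constants that depend only on $d$ by
\begin{equation}
\label{eq:constants}
b=3\cdot5^d,\qquad\theta=(240\,b\,2^b)^{-1},\qquad\kappa=\tfrac13(\theta/2)^{3^d}.
\end{equation}
Let $T$ be the smallest positive integer such that
\begin{equation}
\label{eq:T}
(1-p)^T\le\kappa\qquad\text{and}\qquad(18T)^d(1-p)^{2T}\le1 .
\end{equation}
Both conditions hold for $T=\lceil Cp^{-1}\log(1/p)\rceil$ with $C=C(d)$ large, because then $(1-p)^T\le p^C$. We set
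\begin{equation}
\label{eq:thresholds}
D_*=3T=O(p^{-1}\log(1/p)),\qquad\ell=6T,\qquad\eta_*=\frac{\kappa}{16\cdot3^d\,\ell^{d+1}} .
\end{equation}
Until the end of Section \ref{ssec:combined} we assume that $D\ge D_*$ and $\eta\le\eta_*$.

Partition $\mathbb{Z}^d$ into cubes of side $\ell$, indexed by $\mathbb{Z}^d$ in the natural way. Their nonempty intersections with $\Lambda$ are called \emph{blocks}. For a set $J$ of blocks, $|J|$ is the number of blocks in $J$, and $J^+$ is the set of blocks whose index is within distance one of that of a block in $J$. We write $B^+$ for $\{B\}^+$. When speaking of supports, we identify a set of blocks with the union of its sites.

Divide the layers into $m$ consecutive \emph{windows}, each with between $3T$ and $6T$ layers, and number them starting from the output. Let $\Psi_i$ be the adjoint of the channel of window $i$, that is, its action on observables. The adjoint of a gate fixes any operator that acts as the identity on its qubits. Hence the support of an operator grows by at most distance one in each layer. In particular:
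\begin{itemize}
\item[(L)] If $X$ is supported on $J$, then so long as $\Psi_i$ is being applied to $X$, every gate that meets the current support is contained in $J^+$. The result $\Psi_iX$ is supported on $J^+$.
\end{itemize}

Let $\tau=2^{-n}\tr$ be the normalized trace. For $S\subset\Lambda$, let $E_S$ be the map that takes the normalized partial trace over $S$ and puts the identity in its place. It fixes the Pauli strings that are the identity on $S$ and annihilates all the others. For a set $J$ of blocks define
\[
\Pi_J=\prod_{B\in J}(\id-E_B)\prod_{B\notin J}E_B .
\]
These projections sum to the identity map. The operator $\Pi_JX$ is supported on $J$, and it satisfies $E_B\Pi_JX=0$ for all $B\in J$.

A \emph{cell} is a pair $(B,i)$ of a block and a window, and $\Cc$ denotes the set of cells. For $y\in\mathbb{C}^{\Cc}$ we put
\[
\Pi^{(i)}(y)=\prod_B\big(E_B+y_{(B,i)}(\id-E_B)\big).
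\]
This is the identity map at $y=\one=(1,\dots,1)$, and it erases every qubit at $y=0$.

\subsection{Parametric marginals and their coefficients}

Fix a record $\pi$ on $S$, and let $f=\bigotimes_{x\in\Lambda}2\rho_x$ and $g=\bigotimes_{x\in S}2\pi_x$. Every tensor factor of $f$ and $g$ has normalized trace one. The \emph{parametric marginal} is the polynomial
\begin{equation}
\label{eq:Z}
Z_\pi(y)=\tau\big(f\,\Psi_m\Pi^{(m)}(y)\cdots\Psi_1\Pi^{(1)}(y)\,g\big).
\end{equation}
It satisfies $Z_\pi(0)=1$ and $Z_\pi(\one)=2^{|S|}\Pr(\pi)$.

For $Y\subset\Cc$ write $J_i=\{B:(B,i)\in Y\}$ and $y^Y=\prod_{c\in Y}y_c$. Multiplying out \eqref{eq:Z} gives $Z_\pi(y)=\sum_Yw_\pi(Y)y^Y$, where
\begin{equation}
\label{eq:w}
X_1=\Pi_{J_1}g,\qquad X_{i+1}=\Pi_{J_{i+1}}\Psi_iX_i,\qquad w_\pi(Y)=\tau(f\,\Psi_mX_m).
\end{equation}
If $g_B$ denotes the factor of $g$ on the block $B$, then
\begin{equation}
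\label{eq:X1}
X_1=\bigotimes_{B\in J_1}(g_B-\Id).
\end{equation}
Thus $w_\pi(Y)$ depends only on the part of the record that lies in $J_1$.

Two distinct cells $(B,i)$ and $(B',i')$ are \emph{adjacent} if $|i-i'|\le1$ and the indices of $B$ and $B'$ are within distance two. Each cell has fewer than $b$ neighbours. By a standard bound \cite{bckl13}, at most $(3b)^h$ connected sets of $h$ cells contain a given cell.

\section{Analyticity of conditional probabilities}
\label{sec:analyticity}

The aim of this section is to show that $Z_{\pi'}/Z_\pi$ is analytic and bounded on a polydisc that contains $\one$ in its interior, uniformly in the circuit and the record. We begin with a single window and then pass to the coefficients $w_\pi(Y)$.

\subsection{Contraction over a single window}

We use the normalized Schatten norms $\|X\|_a=\tau(|X|^a)^{1/a}$. They increase with $a$, satisfy H\"older's inequality and are multiplicative over tensor factors. The Pauli strings are orthonormal for $\|\cdot\|_2$. The \emph{weight} of a Pauli string is the number of sites on which it differs from the identity. Maps on a few qubits are extended by the identity map on the rest.

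\begin{lmm}
\label{lmm:norms}
Let $X$ be a Hermitian operator and $1<a\le a'<\infty$.
\begin{itemize}
\item[(i)] Unital channels and their adjoints do not increase $\|X\|_a$. In particular $\|\Pi_JX\|_a\le2^{|J|}\|X\|_a$.
\item[(ii)] If $(1-p)^2(a'-1)\le a-1$, then $\|\Nn^{\otimes n}X\|_{a'}\le\|X\|_a$.
\item[(iii)] If $X$ is a combination of Pauli strings of weight at least $h$, then $\|\Nn^{\otimes n}X\|_2\le(1-p)^h\|X\|_2$.
\item[(iv)] For a gate as in \eqref{eq:gates}, the map $\Delta=\Gamma^*-\Gamma_0^*$ satisfies $\|\Delta X\|_a\le16\eta\|X\|_a$.
\end{itemize}
\end{lmm}

\begin{proof}
Part (i) follows by interpolation between $a=1$ and $a=\infty$, see \cite{pwpr06}, and each $E_B$ is a unital channel. Part (ii) is King's hypercontractivity theorem for products of qubit depolarizing channels \cite{king14}. Part (iii) holds because $\Nn^{\otimes n}$ multiplies a Pauli string of weight $h$ by $(1-p)^h$.

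For (iv), write $(\Gamma-\Gamma_0)(X)=\sum_{P,Q}\chi_{PQ}PXQ$, where $P$ and $Q$ run over the at most 16 Pauli strings on the qubits of the gate. The matrix $\chi$ represents, in the Bell basis, the image of a maximally entangled state under $(\Gamma-\Gamma_0)\otimes\id$. Its trace norm, and hence its Frobenius norm, is at most $\eta$. Therefore $\sum|\chi_{PQ}|\le16\eta$. The adjoint map has the conjugate coefficients, and multiplication by unitaries preserves $\|\cdot\|_a$.
\end{proof}

Define the conjugate exponents
\[
q=1+(1-p)^{2T},\qquad q'=1+(1-p)^{-2T}.
\]
The following lemma is the central estimate. One third of a window carries the exponent from $q$ to $2$, one third contracts, and one third carries the exponent on to $q'$.

\begin{lmm}
\label{lmm:window}
Let $X$ be Hermitian with $\Pi_JX=X$. Then for every window $i$,
\[
\|\Psi_iX\|_{q'}\le\theta^{|J|}\|X\|_q .
\]
\end{lmm}

\begin{proof}
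Let $\mathcal G$ be the set of gates of the window that are contained in $J^+$. By (L), replacing every other gate $\Gamma$ by $\Gamma_0$ does not change $\Psi_iX$. For the gates in $\mathcal G$ we write $\Gamma^*=\Gamma_0^*+\Delta$ and multiply out. This gives
\[
\Psi_iX=\sum_{F\subset\mathcal G}\Psi^FX,
\]
where $\Psi^F$ uses $\Delta$ at the gates in $F$ and $\Gamma_0^*$ at all other gates.

Choose $J_0\subset J$ with $|J_0|\ge3^{-d}|J|$ such that the indices of its blocks are congruent modulo 3 in every coordinate. The sets $B^+$ with $B\in J_0$ are then pairwise disjoint. Fix $F$. We call $B\in J_0$ \emph{clean} if no gate of $F$ is contained in $B^+$, and we let $h(F)$ be the number of clean blocks.

Let $X^{(t)}$ be the result of applying the first $t$ layers of $\Psi^F$ to $X$. Each of these layers applies the noise first and the gates second. For a clean block $B$, let $K_t\subset B^+$ be the set of sites within distance $t$ of $B$. We claim that
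\begin{equation}
\label{eq:traceless}
E_{K_t}X^{(t)}=0\qquad\text{for all }t.
\end{equation}
For $t=0$ this is the assumption on $X$. Suppose that it holds for $t-1$. Let $K$ be the union of $K_{t-1}$ and the supports of those gates of layer $t$ that meet $K_{t-1}$. Then $K_{t-1}\subset K\subset K_t$. The gates just mentioned lie in $B^+$, so they do not belong to $F$. They are therefore of the form $\Gamma_0^*$, which is trace preserving, and so $E_K\Gamma_0^*=E_K$. The other gates of the layer are disjoint from $K$ and commute with $E_K$. The noise also commutes with $E_K$. Since $E_KX^{(t-1)}=E_KE_{K_{t-1}}X^{(t-1)}=0$, we obtain $E_KX^{(t)}=0$, and \eqref{eq:traceless} follows.

By \eqref{eq:traceless}, every Pauli string that occurs in $X^{(t)}$ differs from the identity somewhere in $B^+$, for each clean $B$. Its weight is thus at least $h(F)$.

We now apply Lemma \ref{lmm:norms} layer by layer. In the first $T$ layers, part (ii) lets us multiply $a-1$ by $(1-p)^{-2}$ at each step, which takes the exponent $a$ from $q$ to $2$. In each of the next $T$ layers, part (iii) gains a factor $(1-p)^{h(F)}$. In the following $T$ layers, part (ii) takes the exponent from $2$ to $q'$. In any remaining layers we use part (i) for the noise. The gates outside $F$ never increase the norm, and each gate in $F$ costs a factor $16\eta$. Hence
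\begin{equation}
\label{eq:faults}
\|\Psi^FX\|_{q'}\le(16\eta)^{|F|}(1-p)^{Th(F)}\|X\|_q .
\end{equation}

It remains to sum over $F$. Put $M=3^d\ell^{d+1}$. At most $M$ gates of the window are contained in a set $B^+$, and $|\mathcal G|\le M|J|$. By \eqref{eq:thresholds} we have $(1+16\eta)^M\le e^\kappa\le1+2\kappa\le2$. The sum factorizes over the disjoint groups of gates contained in the sets $B^+$, $B\in J_0$, and the remaining gates of $\mathcal G$. Using \eqref{eq:T} and \eqref{eq:constants} we find
\begin{align*}
\sum_{F}(16\eta)^{|F|}(1-p)^{Th(F)}
&\le(1+16\eta)^{M|J|}\Big((1-p)^T+(1+16\eta)^M-1\Big)^{|J_0|}\\
&\le2^{|J|}(3\kappa)^{3^{-d}|J|}=\theta^{|J|}.\qedhere
\end{align*}
\end{proof}

\subsection{Decay and factorization of the coefficients}

Since $q\le q'$, Lemma \ref{lmm:window} can be applied to one window after another. The choice of $q$ makes the norms of $f$ and $g$ bounded per block.

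\begin{lmm}
\label{lmm:coefficients}
For every record $\pi$ and every $Y\subset\Cc$ the following hold.
\begin{itemize}
\item[(i)] $|w_\pi(Y)|\le(8\theta)^{|Y|}$.
\item[(ii)] If $Y$ is the disjoint union of $Y'$ and $Y''$, and no cell of $Y'$ is adjacent to a cell of $Y''$, then $w_\pi(Y)=w_\pi(Y')w_\pi(Y'')$.
\end{itemize}
\end{lmm}

\begin{proof}
(i) Every single-qubit state $\sigma$ satisfies $\|2\sigma\|_q\le2^{1-1/q}\le2^{q-1}$. The second condition in \eqref{eq:T} reads $(3\ell)^d(q-1)\le1$. Consequently a product of at most $(3\ell)^d$ factors of $f$ or of $g$ has $q$-norm at most $2$. By \eqref{eq:X1} this gives $\|X_1\|_q\le4^{|J_1|}$. Lemmas \ref{lmm:norms}(i) and \ref{lmm:window} give
\[
\|X_{i+1}\|_q\le2^{|J_{i+1}|}\|\Psi_iX_i\|_{q'}\le2^{|J_{i+1}|}\theta^{|J_i|}\|X_i\|_q .
\]
Finally, $\Psi_mX_m$ is supported on $J_m^+$, which has at most $(3\ell)^d|J_m|$ sites. The factors of $f$ on the other sites can be dropped from \eqref{eq:w}. H\"older's inequality and Lemma \ref{lmm:window} then yield
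\[
|w_\pi(Y)|\le2^{|J_m|}\|\Psi_mX_m\|_{q'}\le2^{|J_m|}\theta^{|J_m|}\|X_m\|_q .
\]
Combining these estimates proves the claim.

(ii) Let $J_i',X_i'$ and $J_i'',X_i''$ be the sets and operators in \eqref{eq:w} that belong to $Y'$ and $Y''$. We show by induction that $X_i=X_i'X_i''$. For $i=1$ this is \eqref{eq:X1}. By the definition of adjacency, the sets $(J_i')^+\cup J_{i+1}'$ and $(J_i'')^+\cup J_{i+1}''$ are disjoint, where $J'_{m+1}=J''_{m+1}=\emptyset$. By (L), no gate of window $i$ meets the supports of both evolving factors, so
\[
\Psi_iX_i=(\Psi_iX_i')(\Psi_iX_i'').
\]
The two factors are supported on $(J_i')^+$ and $(J_i'')^+$. As $\Pi_{J_{i+1}}$ acts on each block separately, it follows that $X_{i+1}=X_{i+1}'X_{i+1}''$. For $i=m$ we pair the displayed product with $f$. The result factorizes because $\tau(f\,\cdot\,)$ is a product state.
\end{proof}

\subsection{Region of analyticity}

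Fix a record $\pi$ and its extension $\pi'$ by $\pi_z$. Let $o=(B_z,1)$, where $B_z$ is the block that contains $z$. We write
\[
s=Z_\pi,\qquad v=Z_{\pi'},\qquad u=v/s .
\]

\begin{prp}
\label{prp:analyticity}
The polynomials $s$ and $v$ have no zeros in the polydisc
\[
\mathcal E=\{y\in\mathbb{C}^{\Cc}:|y_c|\le2\text{ for all }c\},
\]
and $3/5\le|u|\le5/3$ on $\mathcal E$. In particular $\Pr(\pi)>0$, and $\Pr(\pi_z\,|\,\pi)=u(\one)/2$.
\end{prp}

\begin{proof}
Fix $y\in\mathcal E$ and any record. For $U\subset\Cc$ let $Z_U=\sum_{Y\subset U}w(Y)y^Y$, where we omit the record from the notation. We prove by induction on $|U|$ that $Z_U\ne0$ and
\begin{equation}
\label{eq:ratio}
\Big|\frac{Z_U}{Z_{U\setminus\{c\}}}-1\Big|\le\frac14\qquad\text{for all }c\in U.
\end{equation}
We have $Z_\emptyset=1$. For the inductive step, sort the sets $Y$ that contain $c$ according to the connected component $\gamma$ of $c$ in $Y$. Lemma \ref{lmm:coefficients}(ii) gives
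\[
Z_U=Z_{U\setminus\{c\}}+\sum_{\gamma}w(\gamma)\,y^\gamma\,Z_{U\setminus\bar\gamma}.
\]
Here $\gamma$ runs over the connected subsets of $U$ that contain $c$, and $\bar\gamma$ consists of $\gamma$ and its neighbours. The set $U\setminus\bar\gamma$ is obtained from $U\setminus\{c\}$ by removing at most $b|\gamma|$ cells. By the induction hypothesis, each removal multiplies the modulus by at most $4/3<2$. Together with Lemma \ref{lmm:coefficients}(i), this bounds the left hand side of \eqref{eq:ratio} by
\[
\sum_{h\ge1}(3b)^h(16\theta)^h2^{bh}=\sum_{h\ge1}5^{-h}=\frac14 .
\]
This proves \eqref{eq:ratio}, and hence $Z_U\neq0$.

By \eqref{eq:X1}, the records $\pi$ and $\pi'$ give the same coefficient to every $Y$ that does not contain $o$. They therefore have the same $Z_{\Cc\setminus\{o\}}$. Applying \eqref{eq:ratio} to both with $U=\Cc$ and $c=o$, we see that $u$ is the quotient of two numbers within $1/4$ of one. The last assertions follow by taking $y=\one$.
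\end{proof}

\section{Sparse polynomial approximation}
\label{sec:sparse}

Proposition \ref{prp:analyticity} allows us to approximate $u(\one)$ by a Taylor polynomial of low degree. The number of parameters grows with $n$ and $D$, but only a bounded number of coefficients of each degree are nonzero. We identify these and show how to obtain them by a projected division.

\subsection{Choice of the multi-index set}

For a multi-index $\alpha\in\mathbb{N}_0^{\Cc}$ let $|\alpha|=\sum_c\alpha_c$, and let $u_\alpha$ be the coefficient of $y^\alpha$ in the Taylor series of $u$ at the origin. For $k\ge1$ define
\[
\A_k=\{\alpha:|\alpha|\le k,\ \supp\alpha\text{ lies in a connected set of at most $k$ cells that contains }o\}.
\]
This set is downward closed: if $\alpha\in\A_k$ and $\beta\le\alpha$ componentwise, then $\beta\in\A_k$. We denote by $W_{\A_k}$ the span of the monomials $y^\alpha$ with $\alpha\in\A_k$. The projection $P_{\A_k}$ discards all other terms of a power series.

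\begin{prp}
\label{prp:sparse}
We have $\#\A_k\le(24b)^k$ and
\[
|u(\one)-(P_{\A_k}u)(\one)|\le\tfrac53\,2^{-k}.
\]
\end{prp}

\begin{proof}
There are at most $k(3b)^k$ connected sets of at most $k$ cells that contain $o$. Each supports at most $\binom{2k}{k}\le4^k$ multi-indices of degree at most $k$. Since $k\le2^k$, the bound on $\#\A_k$ follows.

Next let $\alpha\ne0$ and $U=\supp\alpha$. Setting the variables outside $U$ to zero does not change $u_\alpha$. By Lemma \ref{lmm:coefficients}(ii), both $s$ and $v$ then become products over the connected components of $U$. A component that does not contain $o$ contributes the same factor to $s$ and to $v$, so the quotient does not depend on its variables. Hence $u_\alpha=0$ unless $U$ is connected and contains $o$. As $|U|\le|\alpha|$, we conclude that $P_{\A_k}u$ is the full Taylor polynomial of $u$ of total degree $k$.

The function $\zeta\mapsto u(\zeta\one)$ is analytic for $|\zeta|\le2$ and bounded there by $5/3$. By Cauchy's estimate its $j$th Taylor coefficient is at most $\frac53\,2^{-j}$ in modulus. Summing over $j>k$ gives the error bound.
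\end{proof}

\subsection{Normalization in the polynomial space}

The next lemma shows that $P_{\A_k}u$ is determined by the projections of $s$ and $v$ alone. This is so even though these projections need not be close to $s$ and $v$ at $y=\one$.

\begin{lmm}
\label{lmm:division}
The equation
\begin{equation}
\label{eq:galerkin}
P_{\A_k}\big(s\,u^{(k)}\big)=P_{\A_k}v
\end{equation}
has a unique solution $u^{(k)}\in W_{\A_k}$, namely $u^{(k)}=P_{\A_k}u$. Its coefficients satisfy
\begin{equation}
\label{eq:recursion}
u^{(k)}_\alpha=v_\alpha-\sum_{0\ne\beta\le\alpha}s_\beta\,u^{(k)}_{\alpha-\beta},\qquad\alpha\in\A_k .
\end{equation}
\end{lmm}

\begin{proof}
Since $s_0=1$ and $\A_k$ is downward closed, comparing coefficients in \eqref{eq:galerkin} gives exactly \eqref{eq:recursion}. This system is triangular when the multi-indices are ordered by degree, so it has a unique solution. The Taylor coefficients of $u$ satisfy the same equations because $su=v$.
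\end{proof}

\section{Spectral normalization and sampling}
\label{sec:algorithm}

We now state the algorithms and bound their error and cost. The first computes one conditional probability. The second calls it once for each qubit.

\subsection{Algorithm description}

The polynomials $s$ and $v$ have degree at most one in each variable. Their only nonzero coefficients are thus $w_\pi(Y)$ and $w_{\pi'}(Y)$, attached to the indicator vectors of the sets $Y\subset\Cc$.

\begin{alg}[Spectral normalization]
\label{alg:normalization}
Given a record $\pi$, a new site $z$, a projection $\pi_z$ and an order $k\ge1$, do the following.
\begin{enumerate}
\item[(1)] List the multi-index set $\A_k$.
\item[(2)] For every $Y$ whose indicator vector is in $\A_k$, compute $w_\pi(Y)$ and $w_{\pi'}(Y)$ from \eqref{eq:w} and \eqref{eq:X1}.
\item[(3)] Solve \eqref{eq:galerkin} by the recursion \eqref{eq:recursion}.
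\item[(4)] Return $\Pr_k(\pi_z\,|\,\pi)=u^{(k)}(\one)/2$.
\end{enumerate}
\end{alg}

\begin{alg}[Sequential sampling]
\label{alg:sampling}
Given $\epsilon\in(0,1)$, set $k=\lceil\log_2(8n/\epsilon)\rceil$ and start from the empty record $\pi$. Repeat the following $n$ times.
\begin{enumerate}
\item[(1)] Take the next site $z$ and its measurement $\{\pi_z,\Id-\pi_z\}$.
\item[(2)] Compute $\Pr_k(\pi_z\,|\,\pi)$ by Algorithm \ref{alg:normalization}.
\item[(3)] With this probability append $\pi_z$ to the record. Otherwise append $\Id-\pi_z$.
\end{enumerate}
\end{alg}

\begin{rmk}
The site and the measurement in step (1) may be chosen depending on the earlier outcomes. The analysis below applies without change to such adaptive measurements of the output state.
\end{rmk}

\subsection{Analysis of convergence}

\begin{thm}
\label{thm:conditional}
Let $D\ge D_*$ and $\eta\le\eta_*$, with $D_*$ and $\eta_*$ as in \eqref{eq:thresholds}. For every circuit, every record $\pi$ and every rank-one projection $\pi_z$ at a new site,
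\begin{equation}
\label{eq:bounded}
\tfrac{3}{10}\le\Pr(\pi_z\,|\,\pi)\le\tfrac{7}{10}.
\end{equation}
The output of Algorithm \ref{alg:normalization} satisfies
\[
|\Pr(\pi_z\,|\,\pi)-{\Pr}_k(\pi_z\,|\,\pi)|\le2^{-k}\le(\#\A_k)^{-r},\qquad r=1/\log_2(24b).
\]
The algorithm uses $2^{O(D_*^dk)}$ operations, independently of $n$ and $D$.
\end{thm}

\begin{proof}
The lower bound in \eqref{eq:bounded} follows from Proposition \ref{prp:analyticity}. The upper bound is the lower bound for the projection $\Id-\pi_z$. The error estimate follows from Lemma \ref{lmm:division} and Proposition \ref{prp:sparse}.

We turn to the cost. The connected sets in the definition of $\A_k$ can be listed by adding one neighbour at a time and removing duplicates. Steps (1), (3) and (4) therefore take $2^{O(k)}$ operations.

In step (2) we have $|Y|\le k$, and $J_i=\emptyset$ for all $i>k$. Once this index is passed, $X_i$ is a multiple of the identity and no longer changes. At most $k$ windows must therefore be simulated. By (L), the simulation of window $i$ involves only the at most $(3\ell)^dk$ qubits of $J_i^+$. If $J_{i+1}$ is not contained in $J_i^+$, the coefficient is zero and we stop. Direct matrix computations thus give each coefficient in $2^{O(\ell^dk)}$ operations. There are $2^{O(k)}$ coefficients, and $\ell=2D_*$.
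\end{proof}

\begin{rmk}
Every number formed in Algorithm \ref{alg:normalization} is a polynomial in $p$ and in the entries of the gates, input states and projections near $z$. Its degree and its number of variables are polynomial in $k$ and $\ell$. For rational data, counting bit operations therefore changes the cost only by a polynomial factor.
\end{rmk}

\subsection{Combined error analysis}
\label{ssec:combined}

Because of \eqref{eq:bounded}, an absolute error in a conditional probability is also a relative error. These errors can be multiplied along the chain rule, which gives the main result.

\begin{thm}
\label{thm:sampling}
Let $D\ge D_*$ and $\eta\le\eta_*$, and let $\epsilon\in(0,1)$. For every circuit, Algorithm \ref{alg:sampling} uses $(2n/\epsilon)^{O(D_*^d)}$ operations, and the distribution $\widehat{\Pr}$ of its output satisfies
\[
e^{-\epsilon}\le\widehat{\Pr}(\pi)/\Pr(\pi)\le e^{\epsilon}
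\]
for every outcome $\pi$. Moreover, the probability of any record on a nonempty set $S$ can be computed deterministically within a factor $e^{\pm\epsilon}$ in $(2|S|/\epsilon)^{O(D_*^d)}$ operations.
\end{thm}

\begin{proof}
By Theorem \ref{thm:conditional}, in each round the probabilities used for the two outcomes differ from the true conditional probabilities by at most $\epsilon/(8n)$. The true ones are at least $3/10$, so the relative error is at most $\epsilon/(2n)$. In particular, the numbers used lie in $(0,1)$. Since $|\log(1+t)|\le2|t|$ for $|t|\le1/2$, each of them is within a factor $e^{\pm\epsilon/n}$ of the true value. Multiplying over the $n$ rounds proves the error bound. The cost is $n\,2^{O(D_*^dk)}$ with $k=\lceil\log_2(8n/\epsilon)\rceil$.

For a given record on $S$ we multiply the $|S|$ approximate conditional probabilities in the same way, with $|S|$ in place of $n$.
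\end{proof}

For unitary gates and fixed $p$ and $d$, Theorem \ref{thm:sampling} gives a polynomial-time sampler at all depths above a constant. This is the statement conjectured in \cite{nrg25}, with multiplicative error in place of total variation error.

\begin{rmk}
For $\eta>0$ the output need not approach the uniform distribution, so the theorem has content for arbitrarily deep circuits. It covers, for example, additional amplitude damping at a rate of order $\eta_*$. Some restriction on $\eta$ is to be expected, since non-unital noise can be used to refresh qubits for fault-tolerant computation \cite{refrigerator13}.
\end{rmk}

\subsection{An example on the size of the threshold}

We show that \eqref{eq:bounded} can fail at a depth of order $p^{-1}\log(1/p)$, already for unitary gates on a line. The construction is a simple case of algorithmic cooling \cite{abin96,schulmanvazirani99}.

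Let $p$ be small, and let $L=3^j$ satisfy $L\le p^{-1/4}<3L$. Start with $L$ consecutive qubits in the state $|0\rangle$, and leave them idle for $\lfloor\frac1{40}p^{-1}\log(1/p)\rfloor$ layers. Since $1-p\ge e^{-2p}$, they are now independent bits with bias $\beta\ge p^{1/20}$ towards zero.

The majority of three bits is a balanced function, so some permutation of three bits writes it into the first bit. Apply this permutation recursively in $j$ rounds. With swaps and two-qubit unitaries this takes $O(L^2)$ layers. The probability that any qubit is depolarized during these layers is $O(pL^3)=O(p^{1/4})$.

If no qubit is depolarized, each round replaces the bias $\beta$ by $(3\beta-\beta^3)/2$. This is at least $11\beta/8$ for $\beta\le1/2$, and a fixed number of further rounds takes the bias from $1/2$ to above $0.9$. As $(11/8)^j\ge p^{-0.07}$ for small $p$, there are enough rounds. The final bit is therefore zero with probability at least $0.95-O(p^{1/4})>7/10$.

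Thus the order of $D_*$ is optimal for \eqref{eq:bounded}. We do not claim a matching lower bound for the complexity of sampling.

\section{Observables and the Markov property}
\label{sec:consequences}

Theorem \ref{thm:conditional} also gives information about quantities that involve only part of the output. We record two such results.

\subsection{Pauli expectation values at all depths}

For expectation values the condition on the depth can be dropped, and no average over circuits or input states is needed.

\begin{cor}
\label{cor:pauli}
Fix $d$ and $p$, and let $\eta\le\eta_*$. For every circuit of any depth $D\ge1$, every Pauli string $O$ and every $\epsilon\in(0,1/2)$, the number $\tr(\rho O)$ can be computed deterministically to error $\epsilon$ in a number of operations that is polynomial in $1/\epsilon$ and independent of $n$ and $D$. Here $O$ is given as the list of its non-identity factors.
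\end{cor}

\begin{proof}
Let $h$ be the weight of $O$. The last operation of the circuit is the noise, so $|\tr(\rho O)|\le(1-p)^h$. If $h\ge p^{-1}\log(1/\epsilon)$, we return zero. Assume from now on that $1\le h<p^{-1}\log(1/\epsilon)$.

If $D<D_*$, the backward light cone of $O$ has at most $(2D_*+1)^dh$ qubits. We simulate it directly in $2^{O(D_*^dh)}$ operations.

If $D\ge D_*$, we expand $O$ in the eigenprojections of its factors. This writes $\tr(\rho O)$ as a signed sum of the probabilities of $2^h$ records, and these probabilities sum to one. By Theorem \ref{thm:sampling}, each can be computed within a factor $e^{\pm\epsilon/2}$ in $(4h/\epsilon)^{O(D_*^d)}$ operations. The total error is at most $e^{\epsilon/2}-1\le\epsilon$. In both cases the cost is polynomial in $1/\epsilon$.
\end{proof}

\subsection{Decay of conditional dependence}

Algorithm \ref{alg:normalization} reads only the part of the record that is close to $z$. Its accuracy therefore limits the influence of the rest of the record.

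\begin{cor}
\label{cor:markov}
Let $D\ge D_*$ and $\eta\le\eta_*$, and measure every qubit in a fixed basis. Let $S_1,S_2,S_3\subset\Lambda$ be disjoint, and suppose that the distance between $S_1$ and $S_3$ is at least $4kD_*$ for some integer $k\ge1$. For every outcome on $S_2\cup S_3$, the conditional distribution on $S_1$ is within total variation distance $|S_1|\,2^{1-k}$ of the conditional distribution given the outcome on $S_2$ alone.
\end{cor}

\begin{proof}
A cell that occurs in $\A_k$ belongs to a block whose index is within distance $2(k-1)$ of that of $B_z$. All sites of such a block are at distance less than $2k\ell=4kD_*$ from $z$. By \eqref{eq:X1}, two records that agree at these sites give the same output in Algorithm \ref{alg:normalization}. By Theorem \ref{thm:conditional}, their true conditional probabilities at $z$ differ by at most $2^{1-k}$.

Now reveal the outcomes on $S_1$ one at a time, with and without the conditioning on $S_3$, and couple the two processes optimally at each step. As long as they agree, the next outcomes differ with probability at most $2^{1-k}$. A union bound completes the proof.
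\end{proof}

\section{Conclusions and future prospects}

We have shown that geometrically local circuits with any constant rate of depolarizing noise can be sampled classically in polynomial time, with multiplicative error, at every depth beyond a threshold of order $p^{-1}\log(1/p)$. The proof needs no assumption on the gates other than locality and approximate unitality. Its main step is to perform the normalization of the marginals in a sparse polynomial space, where analyticity of the quotient controls the error.

The result is a statement about complexity. The constants have not been optimized, the degree of the polynomial running time grows as $p$ decreases, and no numerical experiments are reported. Pure dephasing noise is not covered, because it does not damp all Pauli strings. It would be of interest to determine the largest admissible $\eta$ as a function of $p$, and to treat noisy evolution in continuous time. In the latter case the strict light cone (L) would have to be replaced by an estimate such as the Lieb--Robinson bounds with volume tails of \cite{mylz25}.

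\end{document}
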